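\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Umbilical points and symmetries]{Umbilical points and symmetries of hypersurfaces in $\mathbb C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
At a nonumbilical point of a strictly pseudoconvex hypersurface in
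$\C^2$, the Chern--Moser normal form can be made canonical up to a
sign. Chern and Moser asked whether a hypersurface diffeomorphic to
the sphere can consist of such points only. We show that it can.
Moreover, every compact strictly pseudoconvex hypersurface in $\C^2$
is a $C^5$ limit of hypersurfaces without umbilical points. This
follows from an $h$-principle, valid in any complex surface, which
respects finite groups and transversal symmetries. As applications,
we find all closed subgroups of $U(2)$ which preserve a sphere
without umbilical points, and settle the case of circle bundles over
a torus, left open by Ebenfelt and Duong.
\end{abstract}

\section{Introduction}

The local biholomorphic geometry of a real hypersurface in $\C^2$ can
be read from its normal form. This point of view goes back to
Poincar\'e \cite{Po}. It was carried out by Chern and Moser \cite{CM}
at Levi nondegenerate points, and by Kol\'a\v r \cite{Ko1} at points
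of finite type. Normal coordinates are not unique, and much of the
later work concerns the remaining freedom and its relation to
symmetries. In particular, Stanton \cite{S} and Kol\'a\v r \cite{Ko2}
adapted the normalization to rigid hypersurfaces, to tubes, and to
hypersurfaces with a nontransversal symmetry.

At a strictly pseudoconvex point the remaining freedom is a group of
dimension five. The first coefficient which survives the
normalization is Cartan's invariant of order six (\cite{C}), whose
zeros are the umbilical points. At any other point the group can be
reduced to $z\mapsto\pm z$ (\cite{CM}, \cite{W1}). A hypersurface
without umbilical points therefore carries at each point a
distinguished system of normal coordinates, unique up to a sign.
Chern and Moser asked in \cite{CM} whether there are compact
hypersurfaces in $\C^2$ with this property, and whether one of them
is diffeomorphic to the sphere.

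The difficulty is special to dimension two, where umbilical points
generically form curves and persist under $C^6$ small perturbations.
In higher dimensions already a generic real ellipsoid has none
(\cite{W2}). The first question was answered by Ebenfelt, Duong and
Zaitsev \cite{EDZ}. Their examples are quotients of tubes over
circles, diffeomorphic to the three dimensional torus. To our
knowledge the second question has remained open, and the known
results point to a negative answer. Umbilical points exist on all
real ellipsoids (Huang and Ji \cite{HJ}), on all circular
hypersurfaces (Ebenfelt and Duong \cite{ED}), and on generic almost
circular perturbations of the sphere (Ebenfelt and Zaitsev
\cite{EZ}). Rossi's homogeneous CR structures on $S^3$ have no
umbilical points, but they cannot be embedded (\cite{R}, \cite{Bu}).

In this paper we show that the only obstruction to removing umbilical
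points is topological. A compact strictly pseudoconvex hypersurface
$M$ in a complex surface $X$ is a $C^5$ limit of hypersurfaces without
umbilical points if and only if $2c_1(X)$ vanishes on $M$. In $\C^2$
this always holds, so the second question of Chern and Moser has a
positive answer. There are even strictly convex real algebraic
examples arbitrarily close to the unit sphere in the $C^\infty$
topology. We also determine the effect of each of the three kinds of
symmetry considered in \cite{Ko2}.

The proof uses rapidly oscillating perturbations, as in convex
integration (\cite{Gr}, \cite{EM}). The standard theorem does not
apply, since an oscillation in one direction moves Cartan's invariant
along a real line, which may pass through zero. What is needed is a
doubly periodic function with nowhere vanishing trace-free Hessian.
That such functions exist is not our observation. A function of
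essentially the form used in Section 3 is the main ingredient of the
counterexample to the smooth Carath\'eodory conjecture announced in
2026, which to our knowledge is due to L. Alp\"oge. We recall it from
memory and verify all the properties we need. The analogy between the
CR problem and Carath\'eodory's conjecture was pointed out in
\cite{ED}. Our main step is a way of gluing such periodic patterns,
with different lattices and directions, along a system of thin walls.

Section 2 describes how Cartan's invariant depends on the
hypersurface, and Section 3 contains the periodic model. The main
results, Theorems \ref{main} and \ref{approx}, are proved in
Section 4. In Section 5 we find the weak homotopy type of the space of
hypersurfaces without umbilical points, and show that every link in
the correct homology class occurs as an umbilical locus.

Rigid hypersurfaces and tubes are treated in Section 6. For free
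transversal circle actions we settle the case left open in \cite{ED},
while for tubes the $h$-principle fails. In Section 7 we write down a
sphere without umbilical points which has a nontransversal symmetry.
This example does not depend on Sections 4--6. In Section 8 we
classify the unitary groups which preserve a sphere without umbilical
points.

\section{Preliminaries}

Let $M$ be a smooth strictly pseudoconvex hypersurface in a complex
surface $X$, and let $H=T^{1,0}M$. Local holomorphic coordinates are
denoted by $z=x+iy$, $w=u+iv$. We give $z$ weight one and $w$ weight
two.

We recall the facts we need from \cite{CM}. For $p\in M$ and
$0\ne\ell\in H_p$ there are coordinates centered at $p$, with
$\partial/\partial z=\ell$ at $p$, in which $M$ is given by
\begin{equation}\label{nf}
v=|z|^2+c\,z^4\bar z^2+\bar c\,z^2\bar z^4+O_{wt}(7).
\end{equation}
The number $c$ depends only on $\ell$, and we denote it by
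$Q_M(\ell)$. It is a smooth function of $\ell$ and of the $6$-jet of a
defining function at $p$, and
\begin{equation}\label{hom}
Q_M(\lambda\ell)=\lambda^3\bar\lambda\,Q_M(\ell),\qquad\lambda\in\C^*.
\end{equation}
The normalization rests on the following linear statement. Every real
polynomial in $z,\bar z,u$ of weight at most six can be written as
\begin{equation}\label{dec}
\re\,(ig+2\bar zf)\big|_{w=u+i|z|^2}+2\re\,(c\,z^4\bar z^2),
\end{equation}
with holomorphic polynomials $f,g$ and a unique $c\in\C$. The first
summand is the first order change of the hypersurface $v=|z|^2$ under
a holomorphic vector field.

Functions on the fibers of $H$ with the homogeneity (\ref{hom}) form a
complex line bundle $E$. Since $TX|_M$ is the sum of $H$ and a trivial
bundle,
\begin{equation}\label{c1}
c_1(E)=-2c_1(H)=-2c_1(X)|_M.
\end{equation}

\begin{definition}
The section $Q_M$ of $E$ is the \emph{Cartan tensor} of $M$. Its zeros
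are the \emph{umbilical points}. We call $M$ \emph{nonumbilical} if it
has no umbilical points.
\end{definition}

For a symmetric $6$-tensor $T$ we write $T(\ell^4,\bar\ell^2)$ for
$T(\ell,\ell,\ell,\ell,\bar\ell,\bar\ell)$.

\begin{lemma}\label{symbol}
Let $\rho$ be a defining function of $M$ whose Levi form $\mathcal L$
is positive on $H$. Let $r$ be a real function vanishing to order six
at $p$, and let $M'=\{\rho+r=0\}$. Then for $0\ne\ell\in H_p$,
$$
Q_{M'}(\ell)=Q_M(\ell)+\frac{D^6r(\ell^4,\bar\ell^2)}{48\,\mathcal L(\ell)}.
$$
\end{lemma}

\begin{proof}
In coordinates (\ref{nf}) for $M$, the equation of $M'$ differs from
that of $M$ by $r_6(z,\bar z)/\mathcal L(\ell)+O_{wt}(7)$. Here $r_6$
is the part of degree six of $r|_{w=0}$. Hence the coefficient $c$
changes by the number attached to $r_6/\mathcal L(\ell)$ in
(\ref{dec}). The decomposition (\ref{dec}) commutes with rotations of
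$z$. Therefore, among the monomials $z^j\bar z^{6-j}$, only
$z^4\bar z^2$ contributes to this number. Its coefficient in $r_6$ is
$D^6r(\ell^4,\bar\ell^2)/(4!\,2!)$.
\end{proof}

Identify a neighbourhood of $M$ with a part of $M\times\R$, so that
the last coordinate $t$ has positive Levi form on $H$. For a real
function $\psi$ on $M$ with small $C^2$ norm, put
$M_\psi=\{t+\psi=0\}$. We identify the complex tangent spaces of
$M_\psi$ and $M$ by parallel transport in the $t$ direction and
orthogonal projection, using a Hermitian metric. This involves only
the $1$-jet of $\psi$. The Cartan tensor of $M_\psi$ then becomes a
section $\cQ(\psi)$ of $E$. By Lemma \ref{symbol},
\begin{equation}\label{ql}
\cQ(\psi)=S(j^2\psi)\,\nabla^6\psi+R(j^5\psi).
\end{equation}
Here $\nabla^6\psi$ is the symmetrized sixth derivative for a fixed
connection, $S$ and $R$ are smooth, $S(j^2\psi)$ is linear, and
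\begin{equation}\label{s0}
(S(0)T)(\ell)=\frac{T(\ell^4,\bar\ell^2)}{|\ell|^2}
\end{equation}
for the Hermitian metric $|\ell|^2=48\,\mathcal L(\ell)$ on $H$. If a
compact group of biholomorphisms preserves $M$, we make all these
choices invariant, and $\cQ$ is equivariant.

On the unit sphere $S^3$ we take $t=|z|^2+|w|^2-1$, use the radial
projection, and put
$$
L=\bar w\frac{\partial}{\partial z}-\bar z\frac{\partial}{\partial w},
\qquad \cD=L^4\bar L^2.
$$
The linearization of $\cQ$ at the sphere is known (compare \cite{EZ}).
We include a proof in the form we need.

\begin{lemma}\label{lin}
On $S^3$ we have
$\cQ(\psi)(L)=\frac1{48}\cD\psi+O(|j^6\psi|^2)$ for small $j^6\psi$.
\end{lemma}

\begin{proof}
Since $\cQ(0)=0$, it is enough to show that the linearization of
$\psi\mapsto\cQ(\psi)(L)$ agrees with $\cD/48$ at a given point $p$.
Apply (\ref{dec}) in coordinates in which the sphere is $v=|z|^2$. It
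shows that any $\psi$ is near $p$ a sum of functions of three kinds.

The first kind is $\psi=2\re(\bar zh_1+\bar wh_2)$, written in the
original coordinates, with $h_1,h_2$ holomorphic. Such a function is
the first order change of the sphere under a holomorphic flow, so the
linearization vanishes on it. Further,
$\bar L^2(\bar zh_1+\bar wh_2)=0$, and $L^2$ annihilates the conjugate
function. The fields $L$, $\bar L$ and $[L,\bar L]$ span a copy of
$\mathfrak{sl}_2$. Hence $\cD$ is a linear combination of operators
$\bar L^j[L,\bar L]^kL^{j+2}$, and $\cD\psi=0$.

The second kind vanishes to order six at $p$. Here Lemma \ref{symbol}
applies, with $\mathcal L(L)=1$.

The third kind is $O_{wt}(7)$. Such a function does not change
(\ref{nf}). Also $\cD\psi(p)=0$, because $L$ and $\bar L$ lower the
weight by at most one.
\end{proof}

\section{A periodic model}

For $0<\vartheta<\pi$ let
$$
\Sigma_\vartheta=\{\zeta\in\C\setminus\{0\}\ :\ |\arg\zeta|<\vartheta\}.
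$$
If $0<\ep<\pi/4$, then
\begin{equation}\label{sector}
\Sigma_\ep+\bigl(\Sigma_{\pi/2+\ep}\cup\{0\}\bigr)\subset\Sigma_{\pi/2+\ep},
\end{equation}
since the arguments of two nonzero summands differ by less than $\pi$.

Write $\eta=s+it$. For a real parameter $a>0$ put
\begin{equation}\label{theta}
\Theta(\eta)=\cos2s-\cos2t-\frac{\cos4s-\cos4t}{128}+8a\sin s\sin t.
\end{equation}
This function is real, doubly periodic and even.

\begin{lemma}\label{cell}
For every $\ep\in(0,\pi/4)$ there is $a>0$ such that
$$
\omega=\partial_\eta^4\partial_{\bar\eta}^2\Theta
$$
takes its values in a compact subset of $\Sigma_{\pi/2+\ep}$.
\end{lemma}

\begin{proof}
We have
$\partial_\eta^4\partial_{\bar\eta}^2
=\frac1{64}(\partial_s^2+\partial_t^2)^2(\partial_s-i\partial_t)^2$.
This gives
$$
\omega=k(s)+k(t)-ia\cos s\cos t,\qquad k(s)=-\cos2s+\tfrac12\cos4s.
$$
With $c=-\cos2s$ we get $k=c^2+c-\frac12$. Hence $k\ge-\frac34$
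everywhere, and $k(s)=\frac32$ when $\cos s=0$. Thus
$\re\omega\ge\frac34$ wherever $\cos s\cos t=0$. By periodicity,
$|\cos s\cos t|\ge c_0>0$ on the set $\{\re\omega\le0\}$, which does
not depend on $a$. On this set $\re\omega\ge-\frac32$ and
$|\im\omega|\ge ac_0$. It remains to take $a$ large.
\end{proof}

The mean value of $\omega$ is zero. So $\Sigma_{\pi/2+\ep}$ cannot be
replaced here by an open half plane.

\section{Removal of umbilical points}

We formulate the main result so that it covers pieces of
hypersurfaces, families of hypersurfaces, and the linear operator
$\cD$.

\begin{definition}
Let $W$ be a compact manifold, possibly with boundary, and let
$H\subset\C TW$ be a complex line bundle with $H\cap\bar H=0$. Let $E$
be the bundle of functions on the fibers of $H$ with the homogeneity
(\ref{hom}). Consider a differential operator $\cQ$ which takes real
functions with small $C^2$ norm to sections of $E$. We say that $\cQ$
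is \emph{of Cartan type} if it satisfies (\ref{ql}) and (\ref{s0}) for
some Hermitian metric on $H$.
\end{definition}

\begin{theorem}\label{main}
Let $\cQ$ be of Cartan type, let $\Psi$ be a smooth nowhere vanishing
section of $E$, and let $0<\ep<\pi/4$, $0<\alpha<1$. Let
$K\supset\partial W$ be a closed set, possibly empty, on which
$\cQ(0)/\Psi\in\Sigma_\ep$. Then there are smooth real functions
$\psi$, vanishing near $K$ and arbitrarily small in $C^{5,\alpha}$,
such that
$$
\cQ(\psi)/\Psi\in\Sigma_{\pi/2+\ep}\quad\text{everywhere on } W.
$$
In particular, $\cQ(\psi)$ has no zeros and is homotopic to $\Psi$
through nowhere vanishing sections.

Suppose moreover that a compact Lie group $G$ acts on $W$ and
preserves $H$, $\cQ$, $\Psi$ and $K$. Suppose that outside $K$ no
nonzero tangent vector to an orbit lies in $H+\bar H$. Then $\psi$ can
be chosen $G$-invariant.
\end{theorem}

\begin{proof}
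The first statement is the case of the trivial group. All sets and
cutoff functions below are invariant. We write
$$
q(\psi)=\cQ(\psi)/\Psi,\qquad\Sigma=\Sigma_\ep,\qquad
\Sigma'=\Sigma_{\pi/2+\ep},
$$
and fix $\Theta$ and $\omega$ as in Lemma \ref{cell}.

Let $\chi$ be a cutoff function, and let $\varphi$ be a smooth map to
$\R$ or $\C$ defined near its support. Let $P$ be a smooth periodic
real function on $\R$ or $\C$. Then $\psi_N=N^{-6}\chi P(N\varphi)$
is $O(N^{-1})$ in $C^5$ and $O(N^{\alpha-1})$ in $C^{5,\alpha}$. By
(\ref{ql}), for any fixed $\psi$,
\begin{equation}\label{osc}
\cQ(\psi+\psi_N)=\cQ(\psi)
+\chi\,S(j^2\psi)\bigl[D^6P(N\varphi)\circ d\varphi\bigr]+O(N^{-1}).
\end{equation}
The bracket denotes the tensor $D^6P$, taken at the point $N\varphi$
and evaluated on $(d\varphi,\dots,d\varphi)$. For a finite sum of such
perturbations the middle terms add up.

\smallskip
\emph{Step 1. Local phase functions.}
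Let $p\notin K$. Since $c\mapsto c^4\bar c^2$ maps $\C^*$ onto itself,
there is a complex linear form $\lambda$ on $H_p$ with
$$
\lambda(\ell)^4\,\overline{\lambda(\ell)}^{\,2}=|\ell|^2\,\Psi(\ell).
$$
The stabilizer $G_p$ preserves $\Psi_p$, so by (\ref{hom}) it acts on
$H_p$ by $\pm1$. By the assumption on the orbits, there is a
$G_p$-invariant complement to $T_p(Gp)$ which contains the real plane
underlying $H_p$. Extend $\lambda$ by zero on $\bar H_p$, and then to
a $G_p$-equivariant real linear map from this complement to $\C$.

The slice theorem now gives a neighbourhood $V$ of the orbit, disjoint
from $K$, and a complex function $\varphi$ on $V$ with
$d\varphi=\lambda$ on $H_p$ and $d\varphi=0$ on $\bar H_p$. The
function $\varphi$ is defined up to a sign and is invariant up to a
sign. Hence even functions of $\varphi$ are well defined and
invariant.

Put $h=\varphi+\bar\varphi$. For any real function $h'$ let
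$\sigma(h')=S(0)[(dh')^6]/\Psi$. By (\ref{s0}), along the orbit we
have
$$
\sigma(h)=1,\qquad
S(0)\bigl[D^6\Theta(\eta)\circ d\varphi\bigr]/\Psi=\omega(\eta)
\quad\text{for all }\eta\in\C.
$$
After shrinking $V$ we may assume that on $V$
\begin{equation}\label{chart}
\sigma(h)\in\Sigma,\qquad
S(0)\bigl[D^6\Theta(\eta)\circ d\varphi\bigr]/\Psi\in\Sigma'
\quad\text{for all }\eta\in\C.
\end{equation}

The set $C=\{q(0)\notin\Sigma\}$ is compact and disjoint from $K$.
Choose finitely many such neighbourhoods $V_k$, with functions
$\varphi_k$ and $h_k$. Choose smooth functions $b_k:W\to[0,1]$ with
compact support in $V_k$, so that the interiors of the sets
$\{b_k=1\}$ cover $C$. Let $C'$ be the complement of the union of
these interiors. It is compact, and $q(0)\in\Sigma$ on $C'$. Finally,
choose $\chi_k\ge0$ with compact support in $V_k$ and equal to one on
$\supp b_k$.

\smallskip
\emph{Step 2. The walls.}
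For $j=-1,0,1$ put
$$
h_{kj}=h_k+j\gamma b_k,\qquad\sigma_{kj}=\sigma(h_{kj}).
$$
We fix $\gamma>0$ so small that $\sigma_{kj}\in\Sigma$ on
$\supp\chi_k$. Then we fix $A>0$ so large that
$q(0)+A\sigma_{kj}\in\Sigma$ on $\supp b_k$, for all $k$ and $j$.
These values, together with the values of $q(0)$ on $C'$, form a
compact subset of $\Sigma$. Let $d>0$ be its distance from
$\C\setminus\Sigma$.

Given $\beta>0$, choose a smooth even function $m$ on $\R$, of period
one and mean value zero, with
$$
m(0)=1,\qquad m\ge-\beta.
$$
Let $\theta$ be an even periodic function with $\theta^{(6)}=m$, and
set
$$
\psi_1=AN^{-6}\sum_{k,j}\chi_k\,\theta(Nh_{kj}).
$$
A change of the sign of $\varphi_k$ replaces $h_{kj}$ by $-h_{k,-j}$.
So $\psi_1$ is well defined and invariant. By (\ref{osc}),
\begin{equation}\label{q1}
q(\psi_1)=q(0)+A\sum_{k,j}\chi_k\,\sigma_{kj}\,m(Nh_{kj})+O(N^{-1}).
\end{equation}
Fix $\beta$ so small that the terms of (\ref{q1}) with $m<0$ have
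total modulus less than $d/2$. Take $N$ so large that the remainder is
less than $d/2$. The terms with $m\ge0$ lie in the convex cone
$\Sigma\cup\{0\}$. Adding them to a point of $\Sigma$ does not
decrease its distance from $\C\setminus\Sigma$.

The \emph{walls} form the compact invariant set
$$
Z=\bigcup_{k,j}\{p\in\supp b_k\ :\ Nh_{kj}(p)\in\Z\}.
$$
At a point of $Z$, one term of the sum in (\ref{q1}) equals
$A\sigma_{kj}$. By the choice of $d$, the open set
$$
O=\{q(\psi_1)\in\Sigma\}
$$
therefore contains both $Z$ and $C'$.

We fix $N$ so large that in addition $N>4/\gamma$, that $\psi_1$ is
as small in $C^{5,\alpha}$ as required, and that
\begin{equation}\label{om}
\Omega_k(p,\eta):=
S(j^2\psi_1)\bigl[D^6\Theta(\eta)\circ d\varphi_k\bigr]/\Psi\in\Sigma'
\end{equation}
for $p\in\supp b_k$ and $\eta\in\C$. The last condition holds for
large $N$ by (\ref{chart}) and compactness.

\smallskip
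\emph{Step 3. The walls separate the neighbourhoods.}
Consider a path in $W\setminus Z$ which starts at a point with
$b_k=1$. As long as $b_k\ge\frac12$ on the path, choose a continuous
branch of $\varphi_k$ along it. Neither $Nh_{k0}$ nor $Nh_{k1}$ takes
an integer value, so each of them varies by less than one. Their
difference is $N\gamma b_k$. Thus $b_k$ varies by less than
$2/(N\gamma)<\frac12$, and the path never leaves $\{b_k>\frac12\}$.

Let $U_k$ be the union of those components of $W\setminus Z$ which
meet $\{b_k=1\}$ and meet no set $\{b_l=1\}$ with $l<k$. The sets
$U_k$ are open, invariant and pairwise disjoint, and we have just
shown that $U_k\subset\supp b_k$. A point outside $O$ lies neither in
$C'$ nor in $Z$, so it lies in some $U_k$. The boundary of $U_k$ is
contained in $Z\subset O$. Hence $U_k\setminus O$ is compact.

\smallskip
\emph{Step 4. Filling in.}
Choose $\chi_k'\ge0$ with compact support in $U_k$ and equal to one on
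$U_k\setminus O$. Put
$$
\psi_2=A'(N')^{-6}\sum_k\chi_k'\,\Theta(N'\varphi_k).
$$
Since $\Theta$ is even, $\psi_2$ is well defined and invariant. By
(\ref{osc}),
\begin{equation}\label{q2}
q(\psi_1+\psi_2)=q(\psi_1)
+A'\sum_k\chi_k'\,\Omega_k(\,\cdot\,,N'\varphi_k)+O(1/N').
\end{equation}
At each point at most one term of the sum is nonzero. The values
(\ref{om}) form a compact subset of the open cone $\Sigma'$. So we can
fix $A'$ so large that $q(\psi_1)+A'\Omega_k\in\Sigma'$ on
$\supp b_k\times\C$. We claim that
$$
q(\psi_1)(p)+A'\sum_k\chi_k'(p)\,\Omega_k(p,\eta)\in\Sigma'
\qquad\text{for all }p\in W,\ \eta\in\C.
$$
For $p\notin O$ this follows from the choice of $A'$, since one of the
$\chi_k'$ equals one at $p$. For $p\in O$ it follows from
(\ref{sector}) and (\ref{om}).

The expression above is continuous, and periodic in $\eta$. Its values
therefore form a compact subset of $\Sigma'$, which does not depend on
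$N'$. For large $N'$ the remainder in (\ref{q2}) is harmless and
$\psi_2$ is small in $C^{5,\alpha}$. The function $\psi=\psi_1+\psi_2$
has compact support in $\bigcup V_k$, so it has all the required
properties.
\end{proof}

\begin{theorem}\label{approx}
Let $M$ be a compact strictly pseudoconvex hypersurface in a complex
surface $X$, and let $0<\alpha<1$. Then $M$ is a $C^{5,\alpha}$ limit
of nonumbilical hypersurfaces if and only if $2c_1(X)|_M=0$ in
$H^2(M,\Z)$.

In particular, every compact strictly pseudoconvex hypersurface in
$\C^2$ is such a limit, and there are nonumbilical hypersurfaces in
$\C^2$ diffeomorphic to $S^3$.
\end{theorem}

\begin{proof}
By (\ref{c1}), the condition says that $E$ has a nowhere vanishing
section $\Psi$. It is necessary, because $\cQ(\psi)$ is such a section
when $M_\psi$ is nonumbilical. It is sufficient by Theorem \ref{main},
with $W=M$ and $K=\emptyset$.
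\end{proof}

\begin{remark}\label{sharp}
Both the topology and the angle are optimal. A curve along which $Q_M$
vanishes transversally persists under $C^6$ small perturbations.
Further, let $\psi_j\to0$ in $C^5$. One integration by parts in
(\ref{ql}) shows that $\cQ(\psi_j)\to\cQ(0)$ in the sense of
distributions. So Theorem \ref{main} fails with $\Sigma_{\pi/2}$ in
place of $\S'$$=\Sigma_{\pi/2+\ep}$ whenever $\re(\cQ(0)/\Psi)$ is
negative somewhere.
\end{remark}

\section{Families and prescribed umbilical loci}

Let $\mathcal U$ be a set of compact strictly pseudoconvex
hypersurfaces in $X$ which is open in the $C^5$ topology. Denote by
$\mathcal U_0$ the subset of nonumbilical ones. Denote by $\mathcal F$
the set of pairs $(M,\Psi)$, where $M\in\mathcal U$ and $\Psi$ is a
nowhere vanishing section of $E$ over $M$. We give these spaces the
$C^\infty$ topology.

\begin{proposition}\label{whe}
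The map $M\mapsto(M,Q_M)$ is a weak homotopy equivalence from
$\mathcal U_0$ to $\mathcal F$.
\end{proposition}

\begin{proof}
Let $(M_b,\Psi_b)$ be a family in $\mathcal F$ parametrized by a
closed ball $B$, with $\Psi_b=Q_{M_b}$ for $b\in\partial B$. We have
to deform it into the image of $\mathcal U_0$, keeping it fixed over
$\partial B$. We may assume that the family is smooth.

The hypersurfaces $M_b$ form a compact manifold $W$ fibered over $B$.
Choose their tubular neighbourhoods smoothly in $b$. The Cartan
tensors of the graphs over the fibers then define an operator of
Cartan type on $W$. Apply Theorem \ref{main} with $K=\partial W$, and
take $\psi$ so small that the graphs of $s\psi$, $0\le s\le1$, belong
to $\mathcal U$. First move the hypersurfaces through these graphs,
carrying $\Psi$ along. Then join $\Psi$ to $\cQ(\psi)$ by a segment.
The segment avoids zero, since $\cQ(\psi)/\Psi\notin(-\infty,0]$. Both
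deformations are constant over $\partial B$.
\end{proof}

We call a hypersurface strictly convex if its second fundamental form
is definite.

\begin{corollary}
The space of compact strictly convex nonumbilical hypersurfaces in
$\C^2$ is weakly homotopy equivalent to a circle. In particular, it is
nonempty and connected.
\end{corollary}

\begin{proof}
Let $\mathcal U$ consist of all compact strictly convex hypersurfaces.
Their support functions form a convex set, so $\mathcal U$ is
contractible. The Gauss map identifies each of them with $S^3$ and its
complex tangent spaces with those of $S^3$. Evaluating sections on $L$
we get $\mathcal F=\mathcal U\times C^\infty(S^3,\C^*)$, which is
homotopy equivalent to a circle.
\end{proof}

If $Q_M$ is transversal to the zero section, the umbilical points form
an oriented link Poincar\'e dual to $c_1(E)$. This is the only
restriction on the link.

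\begin{proposition}\label{link}
Let $M\subset X$ be compact and strictly pseudoconvex, and let
$\Gamma\subset M$ be an oriented link Poincar\'e dual to
$-2c_1(X)|_M$. Then $M$ is a $C^{5,\alpha}$ limit of hypersurfaces
whose Cartan tensor is transversal to zero and vanishes exactly on a
link isotopic to $\Gamma$. In particular, every link in $S^3$ is, up
to isotopy, the umbilical locus of a strictly convex hypersurface in
$\C^2$.
\end{proposition}

\begin{proof}
After an isotopy, $\Gamma$ is transversal to the contact structure
(\cite[Section 3.3]{Ge}). By (\ref{c1}) there is a section $\Psi$ of
$E$ which is transversal to zero and has $\Gamma$ as its oriented zero
set. Since $H|_\Gamma$ is trivial, there is a complex function $\eta$
near $\Gamma$ which vanishes on $\Gamma$ and satisfies
$d\eta(\ell)\ne0$, $d\eta(\bar\ell)=0$ along $\Gamma$. Let $e$ be the
section $d\eta(\ell)^4\overline{d\eta(\ell)}^{\,2}/|\ell|^2$ of $E$.
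Consider
$$
\psi_0=2\re\,(a_0\eta^4\bar\eta^2+a_1\eta^5\bar\eta^2+a_2\eta^4\bar\eta^3),
$$
where the $a_j$ are functions on $\Gamma$, extended to a
neighbourhood.

By (\ref{ql}) and (\ref{s0}), $\cQ(\psi_0)=\cQ(0)+48a_0e$ along
$\Gamma$. We choose $a_0$ so that this vanishes. The terms with $a_1$
and $a_2$ then change $\cQ$ by
$$
(240a_1\eta+144a_2\bar\eta)\,e+O(|\eta|^2).
$$
So we can choose $a_1$ and $a_2$ with
$\cQ(\psi_0)=\Psi+O(|\eta|^2)$. Multiply $\psi_0$ by a cutoff function
of $\eta/\delta$ which equals one near $\Gamma$. Its $C^{5,\alpha}$
norm becomes $O(\delta^{1-\alpha})$.

On the resulting hypersurface, the quotient of the Cartan tensor by
$\Psi$ tends to one at $\Gamma$. Apply Theorem \ref{main} to the
complement $W$ of a thin open tube around $\Gamma$, with
$K=\partial W$.
\end{proof}

\section{Rigid hypersurfaces and tubes}

Suppose that a circle acts by biholomorphisms near a compact connected
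strictly pseudoconvex hypersurface $M$. Assume that the action
preserves $M$, is free on $M$, and is transversal to the complex
tangent spaces. Then $M$ is locally rigid, and $M/S^1$ is a compact
Riemann surface. Ebenfelt and Duong \cite{ED} showed that $M$ has
umbilical points unless this surface is a torus, and left the case of
a torus open. The exception is genuine.

\begin{proposition}
The hypersurface $M$ is a $C^{5,\alpha}$ limit of $S^1$-invariant
nonumbilical hypersurfaces if and only if $M/S^1$ is a torus.
\end{proposition}

\begin{proof}
Let $g$ be the genus of $M/S^1$. The bundle $H$ descends to the
tangent bundle of this surface, so $E$ descends to a line bundle of
degree $4g-4$. Hence an invariant nowhere vanishing section of $E$
exists exactly when $g=1$. In that case Theorem \ref{main} applies
with $G=S^1$.
\end{proof}

The unit circle bundle of a negative line bundle over an elliptic
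curve is an example with $g=1$. For circular hypersurfaces in $\C^2$
we have $g=0$, and \cite{ED} gives at least one circle of umbilical
points. This bound is sharp. The following construction is a CR
version of the counterexample to Carath\'eodory's conjecture mentioned
in the introduction.

\begin{proposition}
There is a smooth compact strictly convex hypersurface in $\C^2$,
invariant under $(z,w)\mapsto e^{i\vartheta}(z,w)$, whose umbilical
points form exactly one circle.
\end{proposition}

\begin{proof}
On $S^3\setminus\{w=0\}$ put
$$
\eta=z/w,\qquad\mu=\exp(-|w|^{-1/2}),\qquad\psi=N^{-6}\mu\,\Theta(N\eta).
$$
The function $\psi$ is invariant. It extends smoothly to $S^3$ and is
flat along $\{w=0\}$. We have $L\eta=w^{-2}$ and $\bar L\eta=0$.
Derivatives of order $j\ge1$ of $\eta$ are $O(|w|^{-2j})$, and those
of $\mu$ are $O(\mu|w|^{-2j})$. Hence, uniformly for $w\ne0$,
$$
\cD\psi=\mu\,w^{-8}\bar w^{-4}\bigl(\omega(N\eta)+O(N^{-1})\bigr),
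\qquad|j^6\psi|=O(\mu|w|^{-12}).
$$
By Lemma \ref{cell} we can fix $N$ so that
$|\cD\psi|\ge c\,\mu|w|^{-12}$ with $c>0$. The function
$\mu|w|^{-12}$ is bounded, so Lemma \ref{lin} gives
$$
|\cQ(\delta\psi)(L)|\ge(c\delta/48-C\delta^2)\,\mu|w|^{-12}.
$$
For small $\delta>0$ the hypersurface $M_{\delta\psi}$ is strictly
convex and has no umbilical points with $w\ne0$. Its points with $w=0$
are umbilical, since $\psi$ is flat there.
\end{proof}

For tubes, one of the symmetries is complex tangential at each point.
The next statement shows that the assumption on the orbits in Theorem
\ref{main} cannot be omitted.

\begin{proposition}
Let $M$ be a tube $v=F(x)$ with $F''>0$, and let
$\ell=\partial/\partial z+iF'\partial/\partial w$. Then $Q_M(\ell)$ is
a real function of $x$. If this function takes both signs, as it does
for $F=x^2+x^7$ near zero, then every tube sufficiently close to $M$
in $C^5$ has umbilical points.
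\end{proposition}

\begin{proof}
A point of $M$ with $y=y_0$, $u=u_0$ is fixed by the antiholomorphic
symmetry $(z,w)\mapsto(\bar z+2iy_0,\,2u_0-\bar w)$, which takes
$\ell$ to $\bar\ell$. Hence $Q_M(\ell)$ is real. By Lemma
\ref{symbol},
$$
Q_M(\ell)=\frac{F^{(6)}}{768\,F''}+R(F',\dots,F^{(5)})
$$
with $R$ smooth. As in Remark \ref{sharp}, convergence of $F$ in $C^5$
implies convergence of $Q_M(\ell)$ in the sense of distributions. So
a change of sign persists. The tube $v=x^2$ is spherical. Therefore
$F=x^2+x^7$ gives $Q_M(\ell)=cx+O(x^2)$ with $c>0$.
\end{proof}

\section{Nontransversal symmetries}

Consider the circle action
\begin{equation}\label{anti}
(z,w)\mapsto(e^{i\vartheta}z,\,e^{-i\vartheta}w).
\end{equation}
On $S^3$ it is free, and it is complex tangential along the torus
$|z|=|w|$. The functions
$$
\eta=zw,\qquad\tau=|w|^2-|z|^2
$$
are invariant. With $\eta$ as a global phase function, this torus is
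the only wall we need.

Let $\Theta$ be as in Lemma \ref{cell}, with $\ep=\pi/8$. Put
\begin{equation}\label{ex}
\psi=(\eta^2+\bar\eta^2)(\tau^4+2\tau^6)+AN^{-6}\,\Theta(N\eta).
\end{equation}

\begin{proposition}\label{explicit}
If first $A$ and then $N$ are chosen large enough, $\cD\psi$ has no
zeros on $S^3$. Consequently, for all small $\delta\ne0$, the equation
$$
|z|^2+|w|^2+\delta\psi=1
$$
defines near $S^3$ a real analytic strictly convex nonumbilical
hypersurface, invariant under (\ref{anti}).
\end{proposition}

\begin{proof}
We have
\begin{equation}\label{rel}
L\eta=\tau,\qquad L\bar\eta=0,\qquad L\tau=-2\bar\eta,
\end{equation}
together with the conjugate relations. Denote by $\psi_0$ the first
summand in (\ref{ex}). We compute $\cD\psi_0$ on the torus $\tau=0$,
where $|\eta|^2=\frac14$. From (\ref{rel}),
\begin{align*}
\bar L^2(\eta^2\tau^4)&=48\,\eta^4\tau^2,\\
\bar L^2(\eta^2\tau^6)&=120\,\eta^4\tau^4,\\
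\bar L^2(\bar\eta^2\tau^4)&=48\,\eta^2\bar\eta^2\tau^2
 -36\,\eta\bar\eta\,\tau^4+O(\tau^6),\\
\bar L^2(\bar\eta^2\tau^6)&=120\,\eta^2\bar\eta^2\tau^4+O(\tau^6).
\end{align*}
By (\ref{rel}) again, the value of $L^4$ at $\tau=0$ is obtained as
follows. Substitute $-2\bar\eta s$ for $\tau$ and $\eta-\bar\eta s^2$
for $\eta$, leave $\bar\eta$ unchanged, and multiply the coefficient
of $s^4$ by $24$. For the four expressions above this gives
$$
-288,\qquad180,\qquad-5760\,\bar\eta^4,\qquad2880\,\bar\eta^4.
$$
They enter $\cD\psi_0$ with the coefficients $1,2,1,2$. Hence
$\cD\psi_0=72$ on the torus. It follows that $\cD\psi_0\in\Sigma_\ep$
for $|\tau|\le\tau_0$, with some $\tau_0>0$.

For fixed $A$, (\ref{rel}) also gives
$$
\cD\psi=\cD\psi_0+A\tau^6\omega(N\eta)+O(N^{-1}).
$$
Consider $\cD\psi_0+A\tau^6\omega(\eta')$ for arbitrary $\eta'\in\C$.
If $|\tau|\le\tau_0$, it is nonzero by (\ref{sector}). If
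$|\tau|\ge\tau_0$, it is nonzero for large $A$, by Lemma \ref{cell}.
By compactness its modulus has a positive lower bound. So $\cD\psi$
has no zeros for large $N$.

The hypersurface in the statement is the graph of
$\delta\psi+O(\delta^2)$ over $S^3$. By Lemma \ref{lin} it is
nonumbilical for small $\delta\ne0$.
\end{proof}

\section{Symmetries of nonumbilical spheres}

The circle (\ref{anti}) is, up to conjugation, the only nontrivial
connected group of unitary symmetries which a nonumbilical sphere can
have. The full classification is as follows.

\begin{theorem}
For a closed subgroup $G\subset U(2)$ the following conditions are
equivalent.
\begin{enumerate}
\item Some strictly pseudoconvex nonumbilical hypersurface in $\C^2$,
diffeomorphic to $S^3$, is invariant under $G$.
\item The unit sphere is a $C^\infty$ limit of $G$-invariant, strictly
convex, real algebraic nonumbilical hypersurfaces.
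\item Every element of $G$ has determinant $\pm1$, and $G$ does not
contain $SU(2)$.
\end{enumerate}
\end{theorem}

Here a real algebraic hypersurface means a smooth connected component
of the zero set of a real polynomial.

\begin{proof}
Clearly (2) implies (1). Let $M$ be as in (1). If $G$ contained
$SU(2)$, then $M$ would be a round sphere, all of whose points are
umbilical. So $G$ does not contain $SU(2)$.

Take an invariant defining function $\rho$, and put
$$
L_\rho=\rho_w\frac{\partial}{\partial z}-\rho_z\frac{\partial}{\partial w},
\qquad q=Q_M(L_\rho).
$$
For $g\in G$ we have $g_*L_\rho=(\det g)L_\rho$. Hence (\ref{hom})
gives
\begin{equation}\label{det}
q=(\det g)^2\,q\circ g.
\end{equation}
Since $M$ is simply connected and $q$ has no zeros, $q=e^\varphi$ for
a continuous function $\varphi$. By (\ref{det}),
$\varphi-\varphi\circ g$ is constant. Integration against the surface
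measure, which is invariant, shows that this constant is zero. Thus
$(\det g)^2=1$, and (3) holds.

Now assume (3). We first find a smooth invariant real function $\psi$
on $S^3$ such that $\cD\psi$ has no zeros. The identity component of
$G$ is a proper closed connected subgroup of $SU(2)$. So it is trivial
or conjugate to the circle (\ref{anti}).

In the first case $G$ is finite. Define a section $\Psi$ of $E$ by
$\Psi(L)=1$. It is invariant, because $(\det g)^2=1$ on $G$. The
linear operator $\psi\mapsto\frac1{48}(\cD\psi)\Psi$ is of Cartan type
and equivariant. Theorem \ref{main} provides the function $\psi$.

In the second case we may assume that the identity component is
(\ref{anti}). Since $G$ normalizes it, every element of $G$ is
diagonal or antidiagonal. As the determinant is $\pm1$, such an
element maps $\eta$ to $\pm\eta$ and $\tau$ to $\pm\tau$. The function
$\Theta$ is even, so (\ref{ex}) is invariant under $G$. We take this
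function for $\psi$ and use Proposition \ref{explicit}.

In both cases, approximate $\psi$ in $C^6(S^3)$ by a real polynomial
and average it over $G$. We obtain an invariant polynomial $P$ such
that $\cD P$ has no zeros on $S^3$. For small $\delta\ne0$, the set
$\{|z|^2+|w|^2+\delta P=1\}$ has a strictly convex invariant component
near $S^3$. This component is nonumbilical by Lemma \ref{lin}, and it
converges to $S^3$ in $C^\infty$ as $\delta\to0$. This proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bu} D. Burns: \textit{Global behavior of some tangential
Cauchy--Riemann equations}, in: Partial differential equations and
geometry (Park City, 1977), Dekker (1979), p. 51--56.

\bibitem{C} E. Cartan: \textit{Sur la g\'eom\'etrie pseudo-conforme
des hypersurfaces de l'espace de deux variables complexes, I},
Ann. Mat. Pura Appl. \textbf{11} (1932), p. 17--90.

\bibitem{CM} S. S. Chern, J. K. Moser: \textit{Real hypersurfaces in
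complex manifolds}, Acta Math. \textbf{133} (1974), p. 219--271.

\bibitem{ED} P. Ebenfelt, N. S. Duong: \textit{Umbilical points on
three dimensional strictly pseudoconvex CR manifolds I: manifolds with
$U(1)$-action}, Math. Ann. \textbf{368} (2017), p. 537--560.

\bibitem{EDZ} P. Ebenfelt, N. S. Duong, D. Zaitsev: \textit{A family
of compact strictly pseudoconvex hypersurfaces in $\C^2$ without
umbilical points}, Math. Res. Lett. \textbf{25} (2018), p. 75--84.

\bibitem{EZ} P. Ebenfelt, D. Zaitsev: \textit{A new invariant equation
for umbilical points on real hypersurfaces in $\C^2$ and
applications}, Comm. Anal. Geom. \textbf{27} (2019), p. 1549--1582.

\bibitem{EM} Y. Eliashberg, N. Mishachev: \textit{Introduction to the
$h$-principle}, Graduate Studies in Mathematics 48, AMS (2002).

\bibitem{Ge} H. Geiges: \textit{An introduction to contact topology},
Cambridge University Press (2008).

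\bibitem{Gr} M. Gromov: \textit{Partial differential relations},
Springer (1986).

\bibitem{HJ} X. Huang, S. Ji: \textit{Every real ellipsoid in $\C^2$
admits CR umbilical points}, Trans. Amer. Math. Soc. \textbf{359}
(2007), p. 1191--1204.

\bibitem{Ko1} M. Kol\'a\v r: \textit{Normal forms for hypersurfaces of
finite type in $\C^2$}, Math. Res. Lett. \textbf{12} (2005),
p. 897--910.

\bibitem{Ko2} M. Kol\'a\v r: \textit{Local equivalence of symmetric
hypersurfaces in $\C^2$}, Trans. Amer. Math. Soc. \textbf{362} (2010),
p. 2833--2843.

\bibitem{Po} H. Poincar\'e: \textit{Les fonctions analytiques de deux
variables et la repr\'esentation conforme}, Rend. Circ. Mat. Palermo
\textbf{23} (1907), p. 185--220.

\bibitem{R} H. Rossi: \textit{Attaching analytic spaces to an analytic
space along a pseudoconcave boundary}, in: Proc. Conf. Complex
Analysis (Minneapolis, 1964), Springer (1965), p. 242--256.

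\bibitem{S} N. K. Stanton: \textit{A normal form for rigid
hypersurfaces in $\C^2$}, Amer. J. Math. \textbf{113} (1991),
p. 877--910.

\bibitem{W1} S. M. Webster: \textit{On the Moser normal form at a
non-umbilic point}, Math. Ann. \textbf{233} (1978), p. 97--102.

\bibitem{W2} S. M. Webster: \textit{Holomorphic differential
invariants for an ellipsoidal real hypersurface}, Duke Math. J.
\textbf{104} (2000), p. 463--475.

\end{thebibliography}

\end{document}
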